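\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\mcg}{MCG}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}

\title{The smallest non-algebraic representations of $\mcg(S_g)$ in $GL(n,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a surface of finite type and genus $g\ge 3$. Put $N(3)=7$, $N(4)=35$ and $N(g)=(3^g-1)/2$ for $g\ge5$. We show that if $n<N(g)$, then every composition factor of a homomorphism $\phi:\mcg(S)\to GL(n,\C)$ comes from a rational representation of $Sp(2g,\C)$. The bound is sharp in every genus. It follows that $\mcg(S)$ has no faithful representation of dimension less than $N(g)$, and that its smallest non-trivial unitary representation has dimension exactly $N(g)$.
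\end{abstract}

\section{Introduction and Statement of Results}

Let $S$ be a connected oriented surface of genus $g$ with finitely many punctures and boundary components, and let $\mcg(S)$ be its mapping class group, with the punctures and the boundary fixed pointwise. Filling in the punctures and capping the boundary gives a closed surface $\widehat S$. The action on $H_1(\widehat S,\Z)$ defines a surjection $\Psi:\mcg(S)\to Sp(2g,\Z)$, whose kernel $\cI(S)$ we call the Torelli group. A representation of $\mcg(S)$ is {\em algebraic} if it has the form $\rho\circ\Psi$ for a rational representation $\rho$ of $Sp(2g,\C)$.

Franks and Handel \cite{FH}, and independently Korkmaz \cite{K1}, improved a result of Funar \cite{Fu} by showing that for $g\ge3$ every representation of dimension less than $2g$ is trivial. The bound $2g$ is the dimension of the first non-trivial algebraic representation. In this article we find the dimension of the first irreducible representation that is not algebraic. Put
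\[
N(g)=\min\Big\{\frac{3^g-1}{2},\ \frac{(2^g-1)(2^g-2)}{6}\Big\}.
\]
Thus $N(3)=7$, $N(4)=35$, and $N(g)=(3^g-1)/2$ for $g\ge5$.

\begin{thm}\label{thm:main}
Let $S$ be a surface of finite type and genus $g\ge3$, and let $\phi:\mcg(S)\to GL(n,\C)$ be a homomorphism with $n<N(g)$. Then every composition factor of $\phi$ is algebraic.
\end{thm}

The restriction on $n$ is optimal for every such $S$. Indeed, the finite quotients $Sp(2g,\Z/3\Z)$ and $Sp(2g,\Z/2\Z)$ of $\mcg(S)$ have irreducible representations of dimensions $(3^g-1)/2$ and $(2^g-1)(2^g-2)/6$ respectively (see \cite{TZ}), and a non-trivial representation with finite image is not algebraic.

Earlier classifications cover a range of dimensions that is linear in $g$. Korkmaz \cite{K2} treated $n=2g$, which accounts for the case $g=3$ of Theorem~\ref{thm:main}. Kasahara \cite{Ka} treated $n=2g+1$ for $g\ge7$. For $g\ge4$ and at most one boundary component, Kaufmann, Salter, Zhang and Zhong \cite{KSZZ} treated $n\le 3g-3$, and Brevidelli \cite{B2} has reached $n\le4g-4$. See \cite{Zh} for two boundary components. Brevidelli \cite{B2} also proves that in dimensions $n\le g(g-1)$ non-separating Dehn twists act unipotently and there is no faithful representation, improving on \cite{K2,B1}.

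Question 1.2 of \cite{KSZZ} asks whether there are irreducible representations of dimension polynomial in $g$ that do not factor through $\Psi$. Theorem~\ref{thm:main} shows that there are none. It also has the following consequences.

\begin{cor}\label{cor:faithful}
Under the hypotheses of Theorem~\ref{thm:main} the group $\phi(\cI(S))$ is unipotent and $\phi$ is not injective. If $\phi$ is unitary, in particular if it has finite image, then it is trivial.
\end{cor}

Write $H=H_1(\widehat S,\C)$, and let $\Lambda^2_0H$ be the non-trivial irreducible summand of $\Lambda^2H$.

\begin{cor}\label{cor:closed}
If $S$ is closed of genus $g\ge4$ and $n<2g^2+g-1$, then every homomorphism $\mcg(S)\to GL(n,\C)$ is a direct sum of copies of $\C$, $H$ and $\Lambda_0^2H$.
\end{cor}

Non-split extensions appear in dimension $2g^2+g-1$, so Theorem~\ref{thm:main} has to be stated for composition factors. We do not attempt to list the extensions.

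Theorem~\ref{thm:main} is the combination of three results. In each of them $S$ has genus $g\ge3$, $\phi:\mcg(S)\to GL(n,\C)$ is a homomorphism, and $T_a$ denotes the Dehn twist about a curve $a$.

\begin{thm}\label{thm:unip}
If $n<N(g)$, then $\phi(T_a)$ is unipotent for every non-separating curve $a$.
\end{thm}

\begin{thm}\label{thm:vanish}
If $\phi$ takes non-separating twists to unipotent matrices and $n<(3^g-1)/2$, then
\begin{equation}\label{eq:vanish}
(\phi(T_{a_1})-I)\cdots(\phi(T_{a_{g-1}})-I)=0
\end{equation}
for all disjoint curves $a_1,\dots,a_{g-1}$ whose union does not separate $S$.
\end{thm}

\begin{thm}\label{thm:torelli}
If $\phi$ is irreducible and satisfies \eqref{eq:vanish}, then $\phi$ is trivial on $\cI(S)$.
\end{thm}

The last theorem has no hypothesis on $n$. Representations satisfying the analogue of \eqref{eq:vanish} with two factors in place of $g-1$ are the order-2 unipotent representations, which are described in \cite{B2} for surfaces with at most one boundary component. The method of letting a subsurface act on the eigenspaces of a disjoint twist, which we use throughout, comes from \cite{FH,K1}.

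\section{Criteria for Commutativity}

This section fixes notation and collects some elementary facts. Replacing punctures by boundary components gives a mapping class group that surjects onto the original one, so from now on all surfaces are compact. Curves are simple and closed, and two curves are {\em dual} if they meet transversely in one point. We use freely the change of coordinates principle and the braid, chain and lantern relations \cite{FM}. A {\em module} is a finite dimensional complex representation, and a {\em factor} is a composition factor. A module is {\em abelian} if the image of the group is abelian, and {\em unipotent} if non-separating twists act unipotently. We do not distinguish group elements from the operators they define.

The first lemma is standard; see \cite[Section 4.4]{FM} or \cite{LP}.

\begin{lemma}\label{lem:gen}
A surface $R$ of genus $h\ge2$ with $l\ge1$ boundary components is a regular neighborhood of the union of a chain $c_1,\dots,c_{2h}$ and disjoint curves $e_1,\dots,e_{l-1}$, each dual to $c_{2h}$ and disjoint from the other $c_i$. Let $c_0$ be a boundary curve of a neighborhood of $c_1\cup c_2\cup c_3$. Then the twists about the curves of $\cC=\{c_0,\dots,c_{2h},e_1,\dots,e_{l-1}\}$ generate $\mcg(R)$. Generators for a closed surface are obtained by capping the case $l=1$.
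\end{lemma}

We call $\cC$ a {\em standard set}. Its curves are non-separating, and any two are disjoint or dual. If $l\ge2$, a short arc across $e_1$ joins two different boundary components. Hence, given any arc joining two different boundary components, there is a standard set in which exactly one curve meets the arc, and meets it once.

\begin{lemma}\label{lem:ab}
Let $R$ have genus $h\ge2$ and let $V$ be a $\mcg(R)$-module.
\begin{enumerate}
\item If the twists about some dual pair commute on $V$, then $V$ is abelian. On an abelian module all non-separating twists act by the same operator. Its order divides $10$, and it is the identity if $h\ge3$.
\item Let $a,e$ be non-separating curves which bound a pair of pants with a boundary component $c$. If $T_a=T_e$ on $V$, for instance if $V$ is abelian, then $T_c=1$ on $V$.
\item The twists about the curves dual to a given non-separating curve $a$ generate $\mcg(R)$.
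\item If $h=2$, $R$ has one boundary component and all factors of $V$ have dimension one, then $V$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:gen} and the fact that the abelianization is $\Z/10\Z$ for $h=2$ and trivial for $h\ge3$; see \cite[Section 2]{FH}.

For (2), choose a four-holed sphere with boundary $c,e_1,e_2,e_3$ and connected complement. In the lantern relation $T_{d_1}T_{d_2}T_{d_3}=T_cT_{e_1}T_{e_2}T_{e_3}$ the curves $d_i,e_i,c$ bound a pair of pants. So $T_{d_i}=T_{e_i}$ on $V$, by change of coordinates.

For (3), let $G$ be the subgroup in question. If $c$ is non-separating and disjoint from or equal to $a$, choose $b$ dual to both. Then $T_b^{-1}T_cT_b=T_{T_c(b)}\in G$, so $T_c\in G$. Now take a standard set containing $a$.

In (4) the image is solvable. It is a quotient of the braid group $B_6$, whose commutator subgroup is perfect.
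\end{proof}

\begin{lemma}\label{lem:mult}
Let $V$ be a $G\times G'$-module and let $\cF$ be a set of isomorphism classes of simple $G'$-modules. There is a $G$-module $M$ with the following properties.
\begin{enumerate}
\item The factors of $M$ are the modules $Y$ for which $Y\boxtimes X$ is a factor of $V$ with $X\in\cF$, and $\dim M$ is the number of $G'$-factors of $V$ in $\cF$, counted with multiplicity.
\item If $r\in\C[G]$ annihilates $M$, then the $G'$-module $rV$ has no factor in $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
By lifting of idempotents, the image of $\C[G']$ in $\End(V)$ contains an idempotent $p$ which has rank one on each factor in $\cF$ and vanishes on the other factors. Take $M=pV$. Then (1) is clear, and (2) holds because $prV=rM$.
\end{proof}

Let $\Gamma_g$ be the mapping class group of a genus $g$ surface with one boundary component, so that $\Gamma_1=B_3$. Every genus $g$ surface contains such a subsurface. Fix $g$ disjoint one-holed tori in it, called the {\em handles}, and a dual pair $a_i,b_i$ in the $i$th handle. Arrange the handles in a row, so that handles $i,\dots,j$ lie in a subsurface with mapping class group $\Gamma_{[i,j]}\cong\Gamma_{j-i+1}$. In particular $\Gamma_{[1,2]}$ and $\Gamma_{[2,3]}$ generate $\Gamma_3$. By $\Gamma_1\times\Gamma_{g-1}$ we mean $\Gamma_{[1,1]}\times\Gamma_{[2,g]}$.

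The handles give an action of $B_3^g$ on any $\Gamma_g$-module $V$. If $Y_1\boxtimes\dots\boxtimes Y_g$ is a factor for this action, we call $(Y_1,\dots,Y_g)$ a {\em pattern} of $V$. Mapping classes permute the handles arbitrarily, so {\em every permutation of a pattern is a pattern}.

Put $\Delta_i=T_{a_i}-T_{b_i}$, and let $K_i$ be the ideal generated by $\Delta_i$ in the subalgebra of $\End(V)$ generated by $T_{a_i}$ and $T_{b_i}$. A simple $B_3$-module is killed by $T_a-T_b$ exactly when it has dimension one.

\begin{lemma}\label{lem:idem}
If no ratio of eigenvalues of $T_{a_i}$ is a primitive sixth root of unity, then $K_i^2=K_i$.
\end{lemma}

\begin{proof}
With $T=T_{a_i}$ and $\Delta=\Delta_i$, the braid relation reads $T^2\Delta-T\Delta T+\Delta T^2=\Delta T\Delta$. The linear map $r\mapsto T^2r-TrT+rT^2$ on $\End(V)$ is invertible by hypothesis, and it preserves $K_i^2$. Hence $\Delta\in K_i^2$.
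\end{proof}

\section{Unipotence of Dehn Twists}

In this section we prove Theorem~\ref{thm:unip}. Let $g\ge3$ and let $V$ be a $\Gamma_g$-module which is not unipotent. We must show that $\dim V\ge N(g)$. We will see that either the dimension is at least four times the minimum for genus $g-1$, or the twists satisfy a quadratic equation which allows a direct count.

Put $c=a_g$, and let $R$ be the surface of genus $h=g-1$ obtained by cutting along $c$. We also write $c$ for one of the two new boundary components. Let $E\ne0$ be the sum of the generalized eigenspaces of $T_c$ for the eigenvalues other than $1$. It is a $\mcg(R)$-module, and $W$ will always denote one of its factors. Since $T_c$ acts on $W$ by a scalar other than $1$, Lemma~\ref{lem:ab}(2) shows that $W$ is not abelian.

Say that $V$ is {\em quadratic with parameter} $\xi\ne1$ if the eigenvalues of $T_c$ on $V$ lie in $\{1,\xi\}$ and the non-separating twists of $R$ are diagonalizable on each $W$. These twists then have both eigenvalues on $W$.

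\begin{prop}\label{prop:count}
Let $V$ be quadratic with parameter $\xi$. If $\xi\ne-1$, then $\dim V\ge(3^g-1)/2$. If $\xi=-1$, then $\dim V\ge(2^g-1)(2^g-2)/6$.
\end{prop}

\begin{proof}
Fix $W$. For $0\le k\le h$ let $R_k$ be the complement in $R$ of the first $k$ handles, and let $W_k\subset W$ be the fixed space of $T_{a_1},\dots,T_{a_k}$. It is a $\mcg(R_k)$-module. By change of coordinates, the joint generalized eigenspace of $T_{a_1},\dots,T_{a_{k+1}}$ in $V$ with eigenvalues $(1,\dots,1,\xi)$ has dimension at least $\dim W_k$. These subspaces are independent, so
\begin{equation}\label{eq:sum}
\dim V\ge\sum_{k=0}^h\dim W_k .
\end{equation}

\noindent{\bf Case 1: ($\xi\ne-1$)}\quad
For $k<h$ extend $a=a_{k+1}$, $b=b_{k+1}$ to a chain $a,b,e$ in $R_k$ whose neighborhood has $c$ as one boundary curve. The other boundary curve $c'$ is non-separating in the uncut surface. By the chain relation,
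\begin{equation}\label{eq:chain}
(T_aT_bT_e)^4=T_cT_{c'}\quad\text{has its eigenvalues on $W$ in }\{\xi,\xi^2\}.
\end{equation}
The chain defines an action of $B_4$ on $W$ through the Hecke algebra with eigenvalues $1,\xi$. Each simple module of this algebra is a factor of one of the five Specht modules, which are as follows \cite{Jo,Ma}.
\[
\begin{array}{l|ccccc}
\text{dimension}&1&3&2&3&1\\
\text{eigenvalues of }T_a&1&1,1,\xi&1,\xi&1,\xi,\xi&\xi\\
\text{value of }(T_aT_bT_e)^4&1&\xi^4&\xi^6&\xi^8&\xi^{12}
\end{array}
\]
On those of dimension at most two, $T_a=T_e$. Those of dimension three are reduced Burau representations up to a character, and they are simple when $\xi^4\ne1$.

The operator $T_aT_e^{-1}$ is diagonalizable on $W$, and it is not the identity by Lemma~\ref{lem:ab}(2). So \eqref{eq:chain} implies that $\xi^4$ or $\xi^8$ lies in $\{\xi,\xi^2\}$, and $\xi$ has order $3$, $6$ or $7$. Then none of $1,\xi^6,\xi^{12}$ lies in $\{\xi,\xi^2\}$, and every $B_4$-factor of $W$ has dimension three. In particular
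\[
\dim W_{k+1}\ge\tfrac13\dim W_k .
\]

The algebra generated by $T_a,T_b$ on $W$ contains an idempotent $p_{k+1}$ which has rank one on each $B_4$-factor. If $\xi$ has order $6$ or $7$, only the fourth module in the table occurs, and we take the projection onto the fixed space of $T_a$. If $\xi$ has order $3$, the Hecke algebra of $B_3$ is semisimple, and we take a primitive idempotent belonging to its two dimensional simple module. Now $p_1\cdots p_kW$ is a $\mcg(R_k)$-module, so applying $p_{k+1}$ divides its dimension by exactly $3$. Hence $\dim W\ge3^h$, and so $\dim W_k\ge3^{h-k}$. The bound follows from \eqref{eq:sum}.

\medskip
\noindent{\bf Case 2: ($\xi=-1$)}\quad
If $k\le h-2$ and $W_k\ne0$, then $W_k$ is not abelian by Lemma~\ref{lem:ab}(2), so $W_{k+1}\ne0$. Thus $W_k\ne0$ whenever $j=h-k\ge1$. Choose a genus $j$ subsurface of $R_k$ with two boundary components, one of them $c$, and let $R'$ be the result of capping $c$. The kernel $\Pi$ of the capping homomorphism is the fundamental group of the unit tangent bundle of $R'$ \cite[Section 4.2]{FM}. The fiber class $T_c$ acts on $W_k$ as $-1$.

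Up to powers of $T_c$, a lift to $\Pi$ of a non-separating simple loop has the form $T_dT_e^{-1}$ with $d,e$ disjoint and non-separating. Its square therefore acts trivially. The group $\pi_1(R')$ has a basis of simple loops which cross pairwise at the base point. These loops and their pairwise products are non-separating and simple, so their lifts commute on $W_k$. Thus $W_k$ is a sum of characters $\Pi\to\{\pm1\}$ which are non-trivial on the fiber.

Such characters correspond equivariantly to quadratic forms on $H_1(R',\Z/2\Z)$ refining the intersection form \cite{J1}. These form two orbits, of sizes $2^{j-1}(2^j\pm1)$. The set of characters occurring in $W_k$ is invariant, so \eqref{eq:sum} gives
\[
\dim V\ge\sum_{j=1}^{g-1}2^{j-1}(2^j-1)=\frac{(2^g-1)(2^g-2)}6.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:three}
Suppose that there is a $B_3$-module $M$ of dimension at most three whose annihilator in $\C[B_3]$, acting through the first handle, kills $E$. Then either $V$ is quadratic or $\dim V\ge2\cdot3^{g-1}$. In both cases $\dim V\ge N(g)$.
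\end{prop}

\begin{proof}
By conjugation the hypothesis holds for every dual pair $a,b$ in $R$.

Suppose first that $M$ is simple of dimension three. Choose a pattern $(Y_1,\dots,Y_g)$ with $Y_g$ not unipotent. Then $Y_i\cong M$ for $i<g$. If $\dim Y_g\ge2$, this pattern has dimension at least $2\cdot3^{g-1}$. Otherwise its $g$ distinct permutations have total dimension $g\,3^{g-1}$. For all other $M$ we show that $V$ is quadratic.

\medskip
\noindent{\bf Step 1: (The Temperley--Lieb relations)}\quad
We claim that there are $\alpha,\beta\in\C^*$ such that, with $F_a=T_a-\alpha$,
\begin{equation}\label{eq:TL}
T_aF_a=\beta F_a,\qquad F_aF_bF_a=-\alpha\beta F_a
\end{equation}
on every $W$ and for every dual pair in $R$. Let $\cA$ be the image of $\C[B_3]$ in $\End(M)$, and let $\cB$ be its image in the endomorphisms of the direct sum of all the $W$. Then $\cB$ is a non-commutative quotient of $\cA$. We first show that $T_a$ satisfies a quadratic equation $q(T_a)=0$ in $\cB$, and that $\dim\cB\le5$.

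If the minimal polynomial of $T_a$ on $M$ has degree at most two, then $T_a-\gamma$ has rank at most one for some $\gamma$. In that case $\cA$ is spanned by $1$, $T_a-\gamma$, $T_b-\gamma$ and the two products of the last two elements, and both assertions follow.

Otherwise $M$ is reducible of dimension three and the minimal polynomial is cubic. Passing to the duals of $M$ and the $W$ if necessary, assume that $M$ has an invariant line, with eigenvalue $\gamma$. Write the minimal polynomial as $(t-\gamma)q(t)$. The line is $q(T_a)M$, so $(T_b-\gamma)q(T_a)=0$ on $M$. Thus every twist about a curve dual to $a$ acts on $q(T_a)W$ as $\gamma$. By Lemma~\ref{lem:ab}(3) this subspace is an abelian submodule of $W$, so it is zero. Hence $\cB$ is a proper quotient of $\cA$. Now $\cA$ lies in the seven dimensional algebra of matrices preserving a line, and that algebra has no ideal of dimension one. So again $\dim\cB\le5$.

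It follows that $\cB=\cH/J$, where $\cH=\C[B_3]/(q(T_a))$ is the six dimensional Hecke algebra and $1\le\dim J\le3$. A minimal two-sided ideal in $J$ is the tensor product of a simple left module and a simple right module, and one of these has dimension one. So $J$ contains an element $f\ne0$ with $T_af=T_bf=\beta f$, or with $fT_a=fT_b=\beta f$, where $q(t)=(t-\alpha)(t-\beta)$. In the first case $f$ lies in $F_a\cH\cap F_b\cH$. Using the basis $1,F_a,F_b,F_aF_b,F_bF_a,F_aF_bF_a$, one sees that this intersection is spanned by
\[
F_aF_bF_a+\alpha\beta F_a=F_bF_aF_b+\alpha\beta F_b .
\]
The second case is symmetric. This proves \eqref{eq:TL}.

\medskip
\noindent{\bf Step 2: (The chain relation)}\quad
Let $a,b,e$ be a chain in $R$ with boundary curves $d,d'$, and put $\theta=T_bT_eT_aT_b$. In $B_4$ we have $(T_aT_bT_e)^4=\theta^2T_a^2T_e^2$. From \eqref{eq:TL} we get $T_aT_bF_a=\alpha F_bF_a$ for every dual pair. Hence $\theta F_a=\alpha^2F_eF_bF_a$, and $\theta^2F_a=\alpha^4F_aF_bF_eF_bF_a=\alpha^6\beta^2F_a$. Therefore
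\begin{equation}\label{eq:slide}
T_dT_{d'}=\kappa\,T_e^2\quad\text{on }F_aW,\qquad\text{where }\kappa=\alpha^6\beta^4 .
\end{equation}

\noindent{\bf Step 3: (The lantern relation)}\quad
Put $r=\beta/\alpha$. Let $\lambda\ne1$ be an eigenvalue of $T_c$, and choose $W$ on which $T_c=\lambda$. In the uncut surface choose a four-holed sphere $Z$ with connected complement and boundary $a,e_1,e_2,c$. The lantern relation gives
\[
T_{d_1}T_{d_2}T_{d_3}=\lambda\beta\,T_{e_1}T_{e_2}\quad\text{on }F_aW\ne0 .
\]
Here all the $d_i$ and $e_i$ are non-separating in $R$, and we number them so that $a,e_1,d_1$ bound a pair of pants. There is a chain $a,b,e_1$ in $R$ with $d_1$ as one boundary curve and with the other boundary curve outside $Z$. So by \eqref{eq:slide}, $T_{d_1}$ commutes on $F_aW$ with $T_{d_2}$ and $T_{d_3}$. It follows that all five twists commute there. Their eigenvalues lie in $\{\alpha,\beta\}$, and a common eigenvector shows that $\lambda$ is a power of $r$.

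In particular $\alpha\ne\beta$. So non-separating twists of $R$ are diagonalizable on each $W$, and both eigenvalues occur. Consequently $\alpha$ and $\beta$ are powers of $r$ as well.

\medskip
\noindent{\bf Step 4: (The eigenvalues)}\quad
Consider the joint eigenvalues $(\mu,\nu)$ on $V$ of the twists about two disjoint curves whose union does not separate. This set of pairs is symmetric, and $\mu\ne1$ implies $\nu\in\{\alpha,\beta\}$. Every eigenvalue $\lambda\ne1$ is paired with both $\alpha$ and $\beta$, one of which is not $1$. So $\lambda\in\{\alpha,\beta\}$. It remains to show that $1\in\{\alpha,\beta\}$.

Suppose not. Then $r$ has order at least three. Take a chain $a,b,e$ in $R$ with boundary $c,c'$, and consider the joint eigenvalues of $(T_c,T_a,T_e)$ on $V$. The three curves bound a pair of pants with connected complement, so this set of triples is symmetric. By Lemma~\ref{lem:ab}(2) it contains $(\lambda,\beta,\alpha)$ for $\lambda=\alpha$ and for $\lambda=\beta$. Hence it also contains $(\alpha,\beta,\beta)$.

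If $(\lambda,\beta,\nu)$ is one of these three triples, then \eqref{eq:slide} shows that $(\beta,\kappa\nu^2/\lambda)$ is a joint eigenvalue of $(T_a,T_{c'})$. Thus $\kappa\nu^2/\lambda\in\{\alpha,\beta\}$. The three triples give
\[
\kappa\in\{1,r\},\qquad\kappa\in\{r,r^2\},\qquad\kappa r^2\in\{1,r\}.
\]
So $\kappa=r$ and $r^3=1$. But then $\alpha^3=\beta^3=1$, so $\kappa=\beta$ and $\alpha=1$, a contradiction.
\end{proof}

One more lemma is needed to obtain the exact bound in genus four. The seven standard generators of $\Gamma_3$ form the diagram $E_7$. Let $U$ denote the seven dimensional module in which they act as the negatives of the simple reflections; this is the seven dimensional representation of $Sp(6,\Z/2\Z)$.

\begin{lemma}\label{lem:small}
A simple $\Gamma_3$-module $X$ which is not unipotent and has dimension at most $11$ is isomorphic to $U$.
\end{lemma}

\begin{proof}
It suffices to show that $T_{a_1}^2=1$ on $X$. For then $X$ is a simple module of the Weyl group of type $E_7$. Those of dimension between $2$ and $14$ are the reflection representation and its product with the sign character. Only in the latter do the generators have determinant one, as they must since $\Gamma_3$ is perfect.

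Apply Lemma~\ref{lem:mult} to $\Gamma_1\times\Gamma_2$, with $\cF$ the simple modules of dimension greater than one. These have dimension at least four by \cite[Theorem 1.1]{FH}, so $\dim M\le2$. If $r$ annihilates $M$, then $rX$ is abelian for $\Gamma_{[2,3]}$ by Lemma~\ref{lem:ab}(4). So $r$ kills $Q=K_3X\ne0$. The space $Q$ is invariant under $\Gamma_{[1,2]}$, so $r$ kills $Q$ when it acts through any dual pair in the corresponding subsurface.

\medskip
\noindent{\bf Case 1: ($M$ is simple of dimension two)}\quad
Every pattern of $Q$ begins with $M,M$, and every pattern of $X$ whose last entry has dimension at least two is a pattern of $Q$. By symmetry, the only pattern having an entry of dimension at least two is $(M,M,M)$. It occurs once, because $\dim X<16$. Thus $K_3X$ is the unique $B_3^3$-submodule of this type, and the same is true of $K_1X$. This subspace is invariant under $\Gamma_{[1,2]}$ and $\Gamma_{[2,3]}$, so $X=Q$ has dimension $8$. By Propositions~\ref{prop:three} and~\ref{prop:count}, $X$ is quadratic with parameter $-1$. So $T_{a_1}$ has the eigenvalues $1$ and $-1$ on $M$, and $T_{a_1}^2=1$ on $X$.

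\medskip
\noindent{\bf Case 2: (All factors of $M$ have dimension one)}\quad
There are $\gamma,\gamma'$ with $(T_b-\gamma)(T_a-\gamma')=0$ on $M$, and hence on $Q$. By Lemma~\ref{lem:ab}(3), $\Gamma_{[1,2]}$ acts by scalars on $(T_a-\gamma')Q$. It also acts by scalars on the quotient, so it acts on $Q$ through an abelian group.

If $\lambda\ne1$ is an eigenvalue of $T_{a_1}$ on $X$, then $\Delta_3$ does not kill its generalized eigenspace, by Lemma~\ref{lem:ab}(2). So $\lambda$ occurs on $Q$, and $\lambda^{10}=1$. Lemma~\ref{lem:idem} now gives $K_3Q=Q$. Therefore each eigenvalue $\zeta$ of $T_{a_1}$ on $Q$, regarded as a character of $B_3$, gives a pattern $(\zeta,\zeta,Y)$ with $\dim Y\ge2$. The permutations of this pattern have total dimension at least six, so there is only one $\zeta$. Thus $\Delta_3$ kills $(T_{a_1}-\zeta)X$. By Lemma~\ref{lem:ab}(2), applied to the surface cut along $a_1$, we get $(T_{a_1}-1)(T_{a_1}-\zeta)=0$. So $X$ is quadratic, and $\zeta=-1$ by Proposition~\ref{prop:count}.
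\end{proof}

\medskip
\noindent{\bf Theorem~\ref{thm:unip}.}
{\em If $n<N(g)$, then $\phi(T_a)$ is unipotent for every non-separating curve $a$.}

\begin{proof}
We show by induction on $g$ that a $\Gamma_g$-module $V$ which is not unipotent has dimension at least $N(g)$. For $g=3$ this follows from Lemma~\ref{lem:small}. For $g\ge4$ apply Lemma~\ref{lem:mult} to $\Gamma_1\times\Gamma_{g-1}$, with $\cF$ the simple modules that are not unipotent. If $r$ annihilates $M$, then $T_c$ is unipotent on $rV$, so $rE=0$. By Proposition~\ref{prop:three} we may therefore assume that $V$ has at least four factors in $\cF$. For $g\ge5$ this gives $\dim V\ge4N(g-1)\ge N(g)$.

Let $g=4$ and suppose that $\dim V\le34$. By Lemma~\ref{lem:small} there are exactly four factors in $\cF$. At least three of them are $U$, and all have dimension at most $13$. Let $s$ be the character sending non-separating twists to $-1$, and let $Y$ be the two dimensional simple module of the symmetric group $S_3$. The root subsystem $A_2\times A_5\subset E_7$ gives
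\begin{equation}\label{eq:E7}
U|_{\Gamma_1\times\Gamma_2}=(Y\boxtimes s)\oplus(s\boxtimes U'),
\end{equation}
where $U'$ is simple with patterns $(Y,s),(s,Y),(s,s)$.

If $Y\boxtimes X$ is a factor of $V$ with $X\in\cF$, then $X$ is counted twice, so $X=U$. Since $V$ has a pattern $(*,Y,s,s)$, it has a pattern $(Y,*,s,s)$, and so $Y\boxtimes U$ does occur. Hence $(Y,Y,s,s)$ is a pattern, and so is $(s,Y,Y,s)$. The latter belongs to a factor $s\boxtimes X'$ with $X'\in\cF$, where $X'$ has a $\Gamma_1\times\Gamma_2$-factor $Y\boxtimes Z$ and $Z$ has the pattern $(Y,s)$. Exchanging the first two handles shows that $Y\boxtimes s\boxtimes Z$ occurs in $V$, necessarily inside $Y\boxtimes U$. So $Z=U'$ by \eqref{eq:E7}. Thus $X'$ has the patterns $(Y,Y,s)$ and $(Y,s,s)$ and their permutations, and $\dim X'\ge12+6$. This is a contradiction.
\end{proof}

\section{Products of Disjoint Twists}

Define the {\em width} of a non-zero unipotent $\Gamma_g$-module $V$ to be the largest number of non-trivial entries in a pattern. A non-trivial entry has dimension at least two. By Lemma~\ref{lem:idem}, a product of distinct $K_i$ generates an idempotent ideal in the image of $\C[B_3^g]$. Such an ideal is zero if it kills all factors. So a product of $k$ distinct $K_i$ is non-zero exactly when the width is at least $k$.

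\begin{prop}\label{prop:width}
Let $g\ge1$. A unipotent $\Gamma_g$-module of width $g$ has dimension at least $p_g=(3^g+1)/2$. One of width $g-1$ has dimension at least $q_g=(3^g-1)/2$.
\end{prop}

\begin{proof}
This is clear for $g=1$. Let $g\ge2$ and restrict the module $V$ to $\Gamma_1\times\Gamma_{g-1}$.

\medskip
\noindent{\bf Case 1: (Width $g-1$)}\quad
Take a pattern with exactly one trivial entry, and move this entry first to the front and then to the back. We obtain a factor $\C\boxtimes X$ with $X$ of width $g-1$, and a factor $Y\boxtimes X'$ with $\dim Y\ge2$ and $X'$ of width at least $g-2$. By induction $\dim V\ge p_{g-1}+2q_{g-1}=q_g$.

\medskip
\noindent{\bf Case 2: (Width $g$)}\quad
There is a factor $Y\boxtimes X$ with $\dim Y\ge2$ and $X$ of width $g-1$. Apply Lemma~\ref{lem:mult} with $\cF$ the simple unipotent modules of width at least $g-2$. If $\dim M\ge3$, then $\dim V\ge2p_{g-1}+q_{g-1}=p_g$.

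Otherwise $M=Y$ is simple, and the central element $z=(T_{a_1}T_{b_1})^3$ acts on it by a scalar $\zeta$. Then $(z-\zeta)V$ has no factor in $\cF$, so $z=\zeta$ on $Q=K_3\cdots K_gV$. (If $g=2$, then $Q=V$.) The space $Q$ is a $\Gamma_{[1,2]}$-module. Let $\sigma_1,\dots,\sigma_4$ be the twists about a chain in that subsurface beginning with $a_1,b_1$. By conjugation, $\sigma_{i+1}\sigma_i^2\sigma_{i+1}=\zeta\sigma_i^{-2}$ on $Q$. Hence on $Q$
\[
\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3=\zeta\sigma_1^{-2}\sigma_3^2,\qquad
\sigma_4\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3\sigma_4=\zeta^2\sigma_1^{-2}\sigma_3^{-2}.
\]
Both left sides commute with $\sigma_2$ in the braid group. So $\sigma_1^4$ commutes with $\sigma_2$ on $Q$, and since $\sigma_1$ is unipotent, so does $\sigma_1$. Then $K_1Q=0$, contradicting the assumption on the width.
\end{proof}

From now on write $A_i=T_{a_i}-1$ and $B_i=T_{b_i}-1$.

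\medskip
\noindent{\bf Theorem~\ref{thm:vanish}.}
{\em If $\phi$ takes non-separating twists to unipotent matrices and $n<(3^g-1)/2$, then \eqref{eq:vanish} holds.}

\begin{proof}
By Proposition~\ref{prop:width} the width of $V=\C^n$ is at most $g-2$, so $\Delta_1\cdots\Delta_{g-1}=0$. We replace the $\Delta_i$ by the $A_i$ one at a time. Suppose that $\Delta_i$ kills
\[
A_1\cdots A_{i-1}\Delta_{i+1}\cdots\Delta_{g-1}V .
\]
This is a module for the genus two surface obtained by removing the handles $j\le g-1$ with $j\ne i$. By Lemma~\ref{lem:ab}(1), $T_{a_i}$ has finite order on it. Since $T_{a_i}$ is unipotent, $A_i$ kills it. In the end we get $A_1\cdots A_{g-1}=0$.
\end{proof}

\section{Triviality on the Torelli Group}

In this section $V$ is a simple $\mcg(S)$-module with $A_1\cdots A_{g-1}=0$. We construct an equivariant function from tuples of disjoint curves to $V$, and show that it depends only on their homology classes.

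A {\em $k$-system} is a sequence of $k$ disjoint oriented curves with connected complement. The group $\mcg(S)$ is transitive on $k$-systems, and the stabilizer of one is the image of the mapping class group of the cut surface. We write $[x]$ for the class of $x$ in $H_1(\widehat S,\Z)$ and $\bar x$ for $x$ with the opposite orientation. The sign of the intersection form is chosen so that $T_c[x]=[x]+\langle c,x\rangle[c]$. We use three facts about a closed surface of genus $g$.

\begin{enumerate}
\item[(F1)] If the classes of a system are extended to a basis of an isotropic direct summand of the homology, then the system extends to one realizing this basis. This is standard; see \cite[Lemma A.3]{P1}.
\item[(F2)] If $g\ge3$, any two homologous non-separating oriented curves are joined by a sequence of curves in the same class, with consecutive curves disjoint (Putman \cite[Theorem 1.9]{P2}).
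\item[(F3)] If $g\ge3$, the Torelli group is generated by those of its elements which are supported in the complement of some $g-3$ of the $g$ handles (Putman \cite[Theorem B]{P3}).
\end{enumerate}

Fact (F1) holds equally for a surface with one boundary component.

\begin{lemma}\label{lem:PL}
Let $R$ be a surface of genus at least two obtained by cutting $S$ along a system. Let $u$ be an equivariant function from the oriented non-separating curves of $R$ to a $\mcg(R)$-module. Suppose that $u(\bar x)=-u(x)$ and that
\begin{equation}\label{eq:PL}
(T_c-1)u(x)=\langle c,x\rangle\,u(c)
\end{equation}
whenever $c$ and $x$ are dual. Let $\cL$ be the complex span of all pairs $(u(x),[x])$. Then $\cL$ is spanned by the pairs with $x$ in any given standard set $\cC$ for $R$. If $(w,0)\in\cL$, then $w$ is fixed by $\mcg(R)$.
\end{lemma}

\begin{proof}
Equivariance gives \eqref{eq:PL} for disjoint or equal curves, so it holds for all $c,x\in\cC$. Hence the span of the pairs with $x\in\cC$ is invariant under $\mcg(R)$, and by transitivity it is $\cL$. It follows that $(T_c-1)w=\langle c,\eta\rangle u(c)$ for all $(w,\eta)\in\cL$ and $c\in\cC$.
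\end{proof}

Call a non-zero vector $v\in V$ a {\em leading vector of order $d$} if it is fixed by the stabilizer of $(a_1,\dots,a_d)$ and $A_iB_iv=-v$ for $1\le i\le d$. The second condition then holds with $b_i$ replaced by any curve dual to $a_i$ and disjoint from the rest of the system, since the stabilizer is transitive on such curves.

\begin{lemma}\label{lem:exist}
There is a leading vector of some order $d\le g-2$.
\end{lemma}

\begin{proof}
Let $d\ge0$ be maximal with $A_1\cdots A_d\ne0$. The space $A_1\cdots A_dV$ is fixed by every non-separating twist of the surface cut along $a_1,\dots,a_d$. That surface has genus at least two, so the space is fixed by the whole stabilizer, and in particular by each $T_{a_i}$ with $i\le d$. The same holds with $a_i$ replaced by $b_i$. So $A_i^2=B_i^2=0$ on $V_i=\prod_{j\le d,\,j\ne i}A_jV$, and there the braid relation becomes
\begin{equation}\label{eq:ABA}
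A_i+A_iB_iA_i=B_i+B_iA_iB_i .
\end{equation}
Multiplying on the right by $B_i$ shows that $P_i=-A_iB_i$ is idempotent on $V_i$. Hence every non-zero vector of $P_1\cdots P_dV$ is a leading vector.

To see that this space is non-zero, put $V'=P_1\cdots P_{i-1}A_{i+1}\cdots A_dV\subset V_i$ and assume inductively that $A_iV'\ne0$. The space $V'$ is a module for the complement of the handles $j\le d$ with $j\ne i$, which has genus at least three. If $P_iV'=0$, then $A_i=B_i$ on $V'$ by \eqref{eq:ABA}. Lemma~\ref{lem:ab}(1) then gives $A_iV'=0$, a contradiction.
\end{proof}

Fix a leading vector $v$ of {\em minimal} order $d$. If $d=0$ then $V$ is trivial, so assume that $1\le d\le g-2$. Define an equivariant function on $d$-systems by
\[
u(f(a_1),\dots,f(a_d))=fv,\qquad f\in\mcg(S).
\]
Its values span $V$.

\begin{lemma}\label{lem:linear}
If all curves but one are held fixed, then $u$ is the restriction of a linear function of the homology class of the remaining curve. This linear function is defined on the orthogonal complement of the classes of the fixed curves.
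\end{lemma}

\begin{proof}
By symmetry it suffices to consider $u(x)=u(x,a_2,\dots,a_d)$. Let $R$ be $S$ cut along $a_2,\dots,a_d$, and orient $b_1$ so that $\langle b_1,a_1\rangle=1$. Then
\[
u(b_1)=T_{a_1}T_{b_1}v=B_1v,\qquad u(\bar a_1)=T_{b_1}T_{a_1}u(b_1)=T_{b_1}(B_1v-v)=-v,
\]
where the last step uses that $T_{b_1}$ fixes $u(b_1)$. So Lemma~\ref{lem:PL} applies, and we must show that $(w,0)\in\cL$ implies $w=0$. We know that $w$ is fixed by $\mcg(R)$.

Fix $i$ with $2\le i\le d$. The curve $b_i$ becomes an arc joining two boundary components of $R$. Choose a standard set $\cC$ in which just one curve meets this arc, once. Write $w=\sum_{c\in\cC}n_cu(c)$ with $\sum n_c[c]=0$. Pairing with $[b_i]$ shows that the curve meeting $b_i$ has coefficient zero. The other curves $c$ miss $b_i$, so $A_iB_iu(c)=-u(c)$ by equivariance. Hence $A_iB_iw=-w$. If $w$ were non-zero, then after renumbering the handles it would be a leading vector of order $d-1$.
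\end{proof}

By Lemma~\ref{lem:linear}, $u$ does not change when one curve of a system slides across a disk of $\widehat S\setminus S$. So $u$ depends only on the isotopy class of the system in $\widehat S$, and the action on $V$ factors through $\mcg(\widehat S)$. {\em We may therefore assume that $S$ is closed.}

Put $k=\min(d,3)$. Let $\Sigma^*$ be the complement of the handles $k+1,\dots,d$, and let $\Sigma$ be the closed surface obtained by capping $\Sigma^*$. Its genus is $m=g-d+k\ge k+2$. Hold $a_{k+1},\dots,a_d$ fixed and regard $u$ as a function on $k$-systems in $\Sigma^*$. The boundary curves of $\Sigma^*$ are null-homologous in $S$. So, by the argument just given, $u$ descends to $k$-systems in $\Sigma$ and is equivariant for an action of $\mcg(\Sigma)$ on the span of its values.

We will show that this function depends only on homology classes. For $k=1$ this is Lemma~\ref{lem:linear}. In the next two lemmas, orthogonal complements are taken in $H_1(\Sigma,\Z)$.

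\begin{lemma}\label{lem:two}
If $k=2$, then $u(y,z)$ depends only on $[y]$ and $[z]$. If $k=3$ and any one of the three curves is held fixed, then $u$ depends only on the classes of the other two.
\end{lemma}

\begin{proof}
Let $k=2$ and write $u(y,z)=L_y([z])$ with $L_y$ linear on $[y]^\perp$. Disjoint, homologous, non-isotopic curves $y,y'$ cut $\Sigma$ into two pieces of positive genus. For a non-separating curve $z$ of either piece we have $u(y,z)=u(y',z)$ by Lemma~\ref{lem:linear}. The classes of these curves span $[y]^\perp$, so $L_y=L_{y'}$. Now apply (F2).

Let $k=3$. By symmetry we may hold the first curve $x$ fixed. Let $R$ be $\Sigma$ cut along $x$, and write $u(x,y,z)=L_y([z])=L'_z([y])$. Put $\mu(z)=L_z'([x])$. We claim that $\mu(z)$ is a linear function of $[z]\in[x]^\perp$.

Suppose that $Z\subset R$ is a subsurface of genus at most two with one boundary component. There are non-separating curves $y,y'$ in $R\setminus Z$ with $[y']-[y]=[x]$. For non-separating $z\subset Z$ we have $\mu(z)=L_{y'}([z])-L_y([z])$. So $\mu$ respects every linear relation among classes of non-separating curves in $Z$. In particular the equivariant function $\mu$ satisfies the hypotheses of Lemma~\ref{lem:PL}. It is therefore enough to check the linear relations among the classes of a standard set for $R$. Since $R$ has two boundary components, the classes other than $[c_0]$ form a basis of $[x]^\perp$. The only relation is $[c_0]=\pm[c_1]\pm[c_3]$, and it is supported in such a subsurface $Z$. This proves the claim.

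Choose a homomorphism $t:[x]^\perp\to\Z$ with $t([x])=1$, and put
\[
\widetilde L_y=L_y-t([y])\,\mu\quad\text{on }\{[x],[y]\}^\perp .
\]
It suffices to show that $\widetilde L_y=\widetilde L_{y'}$ whenever $[y]\equiv[y']$ modulo $[x]$. Apply (F2) to $\widehat R$, and break isotopies in $\widehat R$ into slides across the two capping disks. This reduces us to disjoint curves $y,y'$ which either cut $R$ into two pieces of positive genus, or bound a pair of pants with one boundary component of $R$. In both cases some piece of positive genus contains a boundary component of $R$. So the classes of the non-separating curves $z$ of the pieces span $\{[x],[y]\}^\perp$. For these curves
\[
L_{y'}([z])-L_y([z])=L'_z([y']-[y])=\big(t([y'])-t([y])\big)\mu(z).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:threevar}
If $k=3$, then $u(x,y,z)$ depends only on $[x]$, $[y]$ and $[z]$.
\end{lemma}

\begin{proof}
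Call a pair of classes $(\eta,\zeta)$ {\em admissible} if $[x],\eta,\zeta$ is a basis of an isotropic direct summand. By Lemma~\ref{lem:two} and (F1), $u(x,y,z)=u_x([y],[z])$ for a function $u_x$ on admissible pairs, which is the restriction of a linear function in each variable separately. By (F2) it suffices to show that $\psi=u_{x'}-u_x$ vanishes when $x'$ is disjoint from $x$, homologous to it and not isotopic to it.

The curves $x,x'$ cut $\Sigma$ into two pieces, with homology groups $H_1,H_2\subset[x]^\perp$. The unimodular lattice $\bar H=[x]^\perp/\Z[x]$ is the orthogonal sum of their images $\bar H_1$ and $\bar H_2$. Let $\omega(\eta,\zeta)$ be the intersection number of the $\bar H_1$-components of $\eta$ and $\zeta$. A class with primitive image in $\bar H$ is {\em pure} if it lies in $H_1$ or $H_2$, and {\em mixed} otherwise. Note that $\omega$ vanishes on an admissible pair with a pure entry.

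\medskip
\noindent{\bf Step 1: (There is $w\in V$ with $\psi(\eta,\zeta)=\omega(\eta,\zeta)\,w$.)}\quad
A pure class is represented by a non-separating curve of one of the pieces. Holding this curve fixed in Lemma~\ref{lem:two}, we see that $\psi$ vanishes on pairs with a pure entry.

A mixed class has the form $\zeta=p\epsilon_1+q\epsilon_2$, with $\epsilon_i\in H_i$ pure and $p,q$ non-zero and coprime. If $[x],\epsilon_1,\epsilon_2,\eta$ is a basis of an isotropic summand, then
\[
\psi(\eta,\zeta)=p\,\psi(\eta,\epsilon_1)+q\,\psi(\eta,\epsilon_2)=0 .
\]
These $\eta$ span $\{[x],\epsilon_1,\epsilon_2\}^\perp$, which is the kernel of $\omega(\cdot,\zeta)$ on $\{[x],\zeta\}^\perp$. So $\psi(\eta,\zeta)=\omega(\eta,\zeta)w_\zeta$ for a vector $w_\zeta$ independent of $\eta$. In the same way $\psi(\eta,\zeta)=\omega(\eta,\zeta)w'_\eta$ for mixed $\eta$. Hence $w_\zeta=w_{\zeta'}$ provided that some $\eta$ is admissible with both $\zeta$ and $\zeta'$ and satisfies $\omega(\eta,\zeta)\,\omega(\eta,\zeta')\ne0$.

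Such an $\eta$ exists if the $\bar H_1$-components of the mixed classes $\zeta,\zeta'$ are linearly independent. To see this, work in $\bar H$. Neither of the two components lies in the rational span of $\zeta$ and $\zeta'$, so both linear forms are non-zero on $\{\zeta,\zeta'\}^\perp$. Choose a unimodular sublattice $D$ of rank four containing $\zeta$ and $\zeta'$. The vectors $\eta_0+\eta_1$, with $\eta_0\in D\cap\{\zeta,\zeta'\}^\perp$ and $\eta_1\in D^\perp$ primitive, are admissible with both classes. They are Zariski dense in $\{\zeta,\zeta'\}^\perp$, so one of them will do. Any two mixed classes can be compared in this way with a third, so $w_\zeta$ is constant.

\medskip
\noindent{\bf Step 2: ($w$ is fixed by $T_c$ if $c$ misses $x\cup x'$ or is dual to both.)}\quad
In the first case $T_c$ preserves $x$, $x'$ and $\omega$, and the assertion follows from equivariance. In the second case choose an admissible pair with $\omega(\eta,\zeta)=1$, and add multiples of $[x]$ to make $\eta$ and $\zeta$ orthogonal to $[c]$. By (F1) we can realize the pair by a system $y,z$ missing $x\cup c$, and by a system $y',z'$ missing $x'\cup c$. Then
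\begin{equation}\label{eq:w}
w=u(x',y',z')-u(x,y,z).
\end{equation}
By Lemmas~\ref{lem:linear} and~\ref{lem:two},
\[
(T_c-1)w=\langle c,x\rangle\big(u(c,y',z')-u(c,y,z)\big)=0 .
\]

\noindent{\bf Step 3: ($w=0$.)}\quad
Let $R$ be $S$ cut along $a_4,\dots,a_d$. Choose a standard set for $R$ whose chain $c_1,\dots,c_{2m}$ lies in $\Sigma^*$. Since $m\ge5$, one of the two pieces has genus $j$ with $1\le j\le m-3$. By equivariance we may assume that $x\cup x'$ is the boundary of a neighborhood of $c_1\cup\dots\cup c_{2j+1}$. Then $T_{c_0},\dots,T_{c_{2m}}$ fix $w$ by Step 2.

Let $\Sigma_0\subset\Sigma^*$ be a neighborhood of $c_1\cup\dots\cup c_{2m-2}$. It contains $x$ and $x'$, and it has positive genus on both sides of them. So its homology contains an admissible pair with $\omega=1$, and $w$ has an expression \eqref{eq:w} with all six curves in $\Sigma_0$. The remaining curves $e_i$ of the standard set miss $\Sigma_0$, so their twists fix $w$ too. Thus $w$ is fixed by $\mcg(R)$. Since $\Sigma_0$ misses the handles $4,\dots,d$, we also have $A_iB_iw=-w$ for $4\le i\le d$. If $w$ were non-zero, then after renumbering it would be a leading vector of order $d-3$.
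\end{proof}

\medskip
\noindent{\bf Theorem~\ref{thm:torelli}.}
{\em If $\phi$ is irreducible and satisfies \eqref{eq:vanish}, then $\phi$ is trivial on $\cI(S)$.}

\begin{proof}
We have reduced to the case where $S$ is closed. Let $f$ be one of the generators in (F3). Its support meets at most $k$ of the first $d$ handles. After renumbering these handles, $f$ is supported in $\Sigma^*$. It fixes $a_{k+1},\dots,a_d$ and preserves the classes of $a_1,\dots,a_k$. So $fv=v$ by Lemmas~\ref{lem:linear}, \ref{lem:two} and~\ref{lem:threevar}. The fixed space of the normal subgroup $\cI(S)$ is therefore a non-zero submodule, and so it is $V$.
\end{proof}

\section{Linear Representations of $\mcg(S)$}

For $g\ge2$, every finite dimensional complex representation of $Sp(2g,\Z)$ agrees on a subgroup of finite index with a rational representation of $Sp(2g,\C)$. This is superrigidity; see \cite[Section 16]{BMS} and \cite{Mar}.

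\begin{lemma}\label{lem:alg}
If $g\ge 2$, a unipotent $\mcg(S)$-module on which $\cI(S)$ acts trivially is algebraic.
\end{lemma}

\begin{proof}
Compare the resulting representation of $Sp(2g,\Z)$ with the rational representation given by superrigidity. For a non-separating curve $a$, the two images of $\Psi(T_a)$ are unipotent and have the same $l$th power for some $l\ge1$. So they are equal, and these elements generate $Sp(2g,\Z)$.
\end{proof}

\medskip
\noindent{\bf Theorem~\ref{thm:main}.}
{\em Let $S$ be a surface of finite type and genus $g\ge3$, and let $\phi:\mcg(S)\to GL(n,\C)$ be a homomorphism with $n<N(g)$. Then every composition factor of $\phi$ is algebraic.}

\begin{proof}
Each factor is unipotent by Theorem~\ref{thm:unip}, and it satisfies \eqref{eq:vanish} by Theorem~\ref{thm:vanish}. So $\cI(S)$ acts trivially on it by Theorem~\ref{thm:torelli}, and Lemma~\ref{lem:alg} applies.
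\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faithful}]
The Torelli group acts trivially on each factor, so its image is unipotent and hence nilpotent. It contains a free group of rank two, so $\phi$ is not injective. A unipotent unitary matrix is the identity, so the last assertion follows from Theorem~\ref{thm:unip}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
For $g\ge4$ we have $2g^2+g-1\le N(g)$. By the Weyl dimension formula, the only irreducible rational representations of dimension less than $2g^2+g$ are $\C$, $H$ and $\Lambda^2_0H$. Their dimensions are $1$, $2g$ and $2g^2-g-1$. Rational representations are completely reducible, so by Lemma~\ref{lem:alg} it suffices to show that $\cI(S)$ acts trivially on $V=\C^n$.

Let $J$ be the augmentation ideal of $\C[\cI(S)]$. It acts nilpotently. If $JV\ne0$, there is a non-zero equivariant map
\[
H_1(\cI(S),\C)\longrightarrow\Hom(V/JV,\,JV/J^2V).
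\]
Both quotients are algebraic by Lemma~\ref{lem:alg}. By Johnson \cite{J2}, the left side is the irreducible module $\Lambda^3H/H$. So this module embeds in $\Hom(V_1,V_2)$ for two factors of $V$ with $\dim V_1+\dim V_2\le n$. The action of $-I$ shows that exactly one of the two is $H$. The other is not $\C$, so it is $\Lambda^2_0H$. Then $n\ge2g^2+g-1$, a contradiction.
\end{proof}

The bound in Corollary~\ref{cor:closed} is also sharp. Morita's extension of the Johnson homomorphism \cite{Mo} is a non-trivial cocycle with values in $\Lambda^3H/H$, which is a summand of $\Hom(H,\Lambda^2_0H)$. It defines a non-split extension of dimension $2g^2+g-1$.

\end{document}
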